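\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\sB}{{\mathcal B}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\ev}{{\rm ev}}

\title{Lines on Fano manifolds of large pseudoindex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A line on a Fano manifold of Picard number 1 is a rational curve of degree 1 with respect to the ample generator of the Picard group. Koll\'ar asked whether a line always exists, that is, whether the index equals the pseudoindex. We show that if such a manifold of dimension $n$ is covered by rational curves of the smallest anticanonical degree, and this degree is at least $n/4+1$, then these curves are lines. Without any covering assumption, a line exists when the pseudoindex exceeds $n/3$. This answers the question in dimension at most 5, and whenever the index exceeds $n/6$. The proofs combine a vanishing theorem for the boundary of families of two-pointed rational curves with Beraldo's stability theorem for holomorphic spheres.
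\end{abstract}

\maketitle

\noindent MSC2020: 14J45, 14H10, 14F17

\section{Introduction}

Let $X$ be a complex Fano manifold of dimension $n$. By the degree of a curve on $X$ we mean its intersection number with $-K_X$. The {\em index} $r$ of $X$ is the largest integer dividing $K_X$ in ${\rm Pic}(X)$, and the {\em pseudoindex} $\iota$ is the smallest degree of a rational curve on $X$. Thus $r$ divides $\iota$. When $X$ has Picard number 1, we have $r=\iota$ exactly when $X$ contains a {\em line}, a rational curve on which the ample generator of ${\rm Pic}(X)$ has degree 1. Koll\'ar asked whether this is always the case (Problem V.1.13 of \cite{Ko}).

In the literature, the answer is known at two extremes. In dimension 3, lines exist by Shokurov's theorem \cite{Sh} and the classification of threefolds of higher index. For $\iota\geq n$, they exist by the numerical characterizations of projective space \cite{CMS} and of quadrics \cite{Mi}, \cite{DH}. Fano manifolds with $r\geq n-2$ are classified (see \cite{IP}), whereas the classification for $\iota\geq n-2$, completed by Watanabe \cite{Wa}, assumes that the Picard number is at least 2. Recently, Hu and Wu \cite{HW} proved that rational curves generate $H_2(X,\Z)$ (see also \cite{TX}, \cite{Be}). So $r$ is the greatest common divisor of the degrees of rational curves. The problem is to show that it is itself one of these degrees.

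Our main result is the following (see Theorem \ref{t.main} for a version in any Picard number).

\begin{theorem}\label{t.cover}
Let $X$ be a Fano manifold of Picard number 1 which is covered by rational curves of degree $a<2\iota$. If $3\iota+a\geq n+4$, then $X$ contains a line. In particular, if $X$ is covered by rational curves of degree $\iota\geq n/4+1$, then these curves are lines.
\end{theorem}

In a smaller range, the covering assumption can be dropped.

\begin{theorem}\label{t.third}
A Fano manifold of Picard number 1 with $3\iota>n$ contains a line.
\end{theorem}

If there is no line, then $\iota\geq 2r\geq 2$. Hence Theorem \ref{t.third} has the following consequences.

\begin{corollary}\label{c.five}
A Fano manifold of Picard number 1 contains a line if $n\leq 5$, or if $6r>n$, or if $\iota\geq n-2$.
\end{corollary}

To explain the method, consider the function which assigns the number $\lfloor e/\iota\rfloor$ to a rational curve of degree $e<3\iota$. It is additive under degenerations. We extend it, one degree at a time, to an additive deformation invariant of all rational curves. Beraldo's version \cite{Be} of the Cohen--Jones--Segal conjecture implies that such an invariant is the degree of a line bundle. This line bundle has degree 1 on the curves of degree $\iota$.

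An invariant extends to degree $e$ if any two degenerations in a connected family of degree $e$ give the same value. For $e\geq n+3$, this holds because the boundary of the family is connected. In lower degrees, we attach a covering curve of degree $a$ and smooth the union. Two degenerations with different values would then produce a nonzero class of weight zero in the first cohomology of the boundary of the new family, and a vanishing theorem excludes such a class. That theorem is modeled on the vanishing of the rational homology of boundary complexes of affine varieties below the top dimension (see \cite{Pa}). Since spaces of rational curves can be reducible and obstructed, we carry out the smoothing with the help of combs, as in \cite{Ko} and \cite{GHS}.

We do not settle Koll\'ar's question in general. The following cases are the first ones beyond our results.

\begin{question}
Does every Fano manifold of dimension 6 and Picard number 1 contain a line?
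\end{question}

\begin{question}
Does Theorem \ref{t.third} hold under the weaker assumption $\iota\geq n/4+1$?
\end{question}

Section \ref{s.prelim} fixes notation and states the results we quote. The vanishing theorem is proved in Section \ref{s.boundary}. Section \ref{s.invariant} relates additive invariants to line bundles, and Section \ref{s.lines} proves Theorems \ref{t.cover} and \ref{t.third}.

\section{Preliminaries}\label{s.prelim}

The results above are trivial for $n\leq 2$. From now on, $X$ is a complex Fano manifold of dimension $n\geq 3$ and of any Picard number, with a fixed embedding $X\subset\BP^N$. Topological terms refer to the Euclidean topology.

\subsection{Stable maps}\label{ss.stable}

Let $\sM_k(e)$ be the reduced coarse moduli space of $k$-pointed stable maps of genus 0 and degree $e>0$ to $X$ (see \cite{FP}). It is projective. For $R\subset\sM_0(e)$, denote by $\partial R$ the set of members of $R$ with reducible domain. Denote the evaluation morphism by $\ev:\sM_2(e)\to X\times X$. A map $f:\BP^1\to X$ is {\em free} if $f^*T_X$ is globally generated. We use the following standard facts (see Chapter II of \cite{Ko}).
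\begin{itemize}
\item[(1)] The versal deformation space of a member of $\sM_0(e)$ is defined in a smooth germ of some dimension $u$ by $u-(e+n-3)$ equations.
\item[(2)] If all noncontracted components are free, this space is smooth of dimension $e+n-3$, and its general member is irreducible and free.
\item[(3)] The non-free rational curves of degree at most $e$ lie in a proper Zariski closed subset of $X$.
\end{itemize}

For a family of unpointed stable maps over a variety $S$, let $S_2\to S$ be the pullback of the morphism of moduli stacks which forgets two markings. An ordered pair $(x,y)$ of distinct points on a member of the family determines a point of $S_2$. If $S$ is irreducible and normal and the general member is irreducible, then $S_2$ is irreducible and normal, because it is a tower of two families of nodal curves with smooth general fibers.

\subsection{Combs}

Let $f:C=\BP^1\to X$ be nonconstant and let $p\in C$. A {\em comb} $B$ on $(C,p)$ is obtained by attaching $k\geq3$ free curves $Q_1,\ldots,Q_k$, the {\em teeth}, at distinct points $q_j\neq p$ where $f$ is immersive. We require the teeth to be birational onto their images and to have pairwise distinct degrees. The tangent vector of $Q_j$ at $q_j$ defines, up to a scalar, an element $\theta_j\in H^1(C,f^*T_X(-p))$ through the sequence
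$$0\to f^*T_X(-p)\to f^*T_X(q_j-p)\to T_{f(q_j)}X\to 0.$$
The comb is {\em good} if any $k-1$ of the $\theta_j$ span this space. A good comb stays good when teeth are added. The following is a form of the construction in Section 2 of \cite{GHS}.

\begin{lemma}\label{l.comb}
There are good combs on $(C,p)$ whose teeth have arbitrarily large degrees and avoid any given finite subset of $C$. Near a good comb $(B,p)$, the space of one-pointed stable maps is smooth, its evaluation to $X$ is smooth, and its general member is irreducible and free.
\end{lemma}

\begin{proof}
Through each point of $X$ there are free curves of large degree with general tangent direction (IV.3.9 of \cite{Ko}). A section of $f^*\Omega_X\otimes\omega_C(p)$ annihilating general tangent vectors at sufficiently many points is zero. By Serre duality, good combs exist.

Since the teeth are free, the obstructions to deforming the map along a deformation of the pointed domain and of the image of $p$ lie in $H^1(C,f^*T_X(-p))$. The derivative of the obstruction in the direction of the $j$-th smoothing parameter is $\theta_j$. So the equations have independent differentials, and remain independent when the image of $p$ and any one smoothing parameter are prescribed. This gives the remaining assertions.
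\end{proof}

\subsection{Connectedness and stability}

The first result we quote is Grothendieck's connectedness theorem (Expos\'e XIII, Th\'eor\`eme 2.1 of \cite{Gr}).

\begin{theorem}\label{t.Gr}
Let $G$ be the common zero set of $k$ holomorphic functions on an irreducible analytic germ of dimension $u$. Then the irreducible components of $G$ have dimension at least $u-k$. Any two of them are joined by a chain of components whose consecutive intersections have dimension at least $u-k-1$.
\end{theorem}

Let ${\rm Hol}_x$ be the space of holomorphic maps $f:\BP^1\to X$ with $f(0)=x$. Since $X$ is rationally connected, it is simply connected and $\pi_2(X)=H_2(X,\Z)$. The second result is the assertion of Theorem 1.3.1 of \cite{Be} on path components.

\begin{theorem}\label{t.Be}
For a very general point $x\in X$, there are a free curve $\gamma\in{\rm Hol}_x$ and a map $\sigma:{\rm Hol}_x\to{\rm Hol}_x$, sending $f$ to a smoothing of $\gamma\cup f$, with the following properties.
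\begin{itemize}
\item[(i)] Every class in $H_2(X,\Z)$ has the form $[f]-j[\gamma]$ with $f\in{\rm Hol}_x$ and $j\geq0$.
\item[(ii)] If $f,g\in{\rm Hol}_x$ are homologous, then $\sigma^jf$ and $\sigma^jg$ lie in the same path component for some $j$.
\end{itemize}
\end{theorem}

\section{The boundary of a family of two-pointed rational curves}\label{s.boundary}

\begin{definition}
For $0<s<e$, let $\Delta_s\subset\sM_2(e)$ be the closed set of maps having a node which separates the two markings and leaves degree $s$ on the side of the first one. Put $\Delta=\bigcup_s\Delta_s$. For a morphism $Y\to\sM_2(e)$, write $\Delta(Y)$ for the inverse image of $\Delta$, and similarly for subsets of $\Delta$.
\end{definition}

By stability, both sides of a separating node have positive degree. So $\Delta$ is the inverse image of the sum $P$ of the boundary divisors separating the markings in the space of two-pointed stable maps to $\BP^N$. The divisor $P$ is $\Q$-Cartier.

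\begin{lemma}\label{l.positive}
Let $F$ be a fiber of $\ev$. Then $P$ is nef on $F$, and the regular functions on $F\setminus\Delta$ separate the members with irreducible domain.
\end{lemma}

\begin{proof}
By Theorem 1 of \cite{LP}, the class of $P$ is the sum $\psi_1+\psi_2$ of the cotangent classes at the markings. Take a family of members of $F$ over a smooth complete curve, with marked sections $\sigma_1,\sigma_2$. After a finite base change, the components of its generic fiber are geometrically irreducible. Let $T$ be the irreducible surface in the family containing $\sigma_i$. If the fibers of $T$ are contracted in $X$, they form a family of stable pointed rational curves, on which $\psi_i$ has nonnegative degree. Otherwise $-K_X$ pulls back to a nonzero nef class on $T$ orthogonal to $\sigma_i$. Then $\deg\psi_i=-\sigma_i^2\geq0$ by the Hodge index theorem. Thus $P$ is nef on $F$.

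Outside $\Delta$, the two markings lie on the same component. Locally on the base of a family, there is therefore a rational function $t$ with divisor $\sigma_1-\sigma_2$, unique up to a unit from the base. Let $F=\ev^{-1}(x,y)$. For functions $h$ regular at $x$ and $h'$ regular at $y$, expand
$$h\circ f=\sum_{k\geq 0}\alpha_kt^k \ \mbox{ along }\sigma_1,\qquad h'\circ f=\sum_{k\geq 0}\beta_kt^{-k}\ \mbox{ along }\sigma_2.$$
Rescaling $t$ acts on $\alpha_k$ and $\beta_k$ with weights $-k$ and $k$. The polynomials of weight zero in all these coefficients are regular functions on $F\setminus\Delta$. When the domain is irreducible, some $\alpha_k$ and some $\beta_l$ with $k,l>0$ are nonzero. The $\C^*$-orbit of any sufficiently large finite set of coefficients is then closed, so it is determined by the polynomials of weight zero. Hence these determine the Taylor series, and so the map, up to rescaling $t$.
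\end{proof}

\begin{theorem}\label{t.vanishing}
Let $Y$ be an irreducible normal projective variety with a morphism to $\sM_2(e)$ whose image has dimension $m$ and whose general member has irreducible domain.
\begin{itemize}
\item[(i)] If $\dim\ev(Y)\leq m-1$, then $\Delta(Y)\neq\emptyset$.
\item[(ii)] If $D$ is a nonempty open and closed subset of $\Delta(Y)$ with $\dim\ev(D)\leq m-2$, then $D=\Delta(Y)$. In particular, $\Delta(Y)$ is connected if $m\geq 2n+2$.
\item[(iii)] Suppose that $m\geq 2n+3$, and write $\Delta=\Delta'\cup\Delta''$, where $\Delta'$ and $\Delta''$ are unions of some of the $\Delta_s$. Then every locally constant function $\Delta'(Y)\cap\Delta''(Y)\to\Q$ is the difference of a locally constant function on $\Delta'(Y)$ and one on $\Delta''(Y)$.
\end{itemize}
\end{theorem}

\begin{proof}
Put $l=\dim Y-m$. Choose a resolution $Z\to Y$ and a morphism $Z\to\BP^l$ such that $Z\to\sM_2(e)\times\BP^l$ is generically finite and $E=\Delta(Z)$ is a reduced divisor with simple normal crossings. Let $g:Z\to X\times X\times\BP^l$ be the induced morphism. By Lemma \ref{l.positive}, the pullback of $P$ is $g$-nef and big on the components of a general fiber of $g$. A small positive multiple of it rounds up to $E$. The relative Kawamata--Viehweg theorem (Theorem 1-2-3 of \cite{KMM}) gives $R^ig_*\omega_Z(E)=0$ for $i>0$.

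Let $W\subset X\times X$ be Zariski closed and put $T=g^{-1}(W\times\BP^l)$. By the theorem on formal functions, the cohomology of $\omega_Z(E)$ on the formal completion of $Z$ along $T$ vanishes in degrees greater than $\dim W+l$. Formal duality (Theorem III.3.3 of \cite{Ha}) turns this into
\begin{equation}\label{e.vanishing}
H^j_T(Z,\sO_Z(-E))=0\quad\mbox{ for } j<m-\dim W.
\end{equation}

For (i), take $W=\ev(Y)$ and $j=0$.

For (ii), take $W=\ev(D)$. The characteristic function of $D$ gives a section of $\sO_E$ supported in $T$. By (\ref{e.vanishing}) with $j=1$, it extends to a regular function on $Z$, so it is constant.

For (iii), take $W=X\times X$ and $j=2$. Then $H^1(Z,\sO_Z)\to H^1(E,\sO_E)$ is surjective. This map is ${\rm Gr}_F^0$ of the morphism of mixed Hodge structures $H^1(Z)\to H^1(E)$ (see \cite{PS}). Since $H^1(Z)$ is pure of weight 1, and the weight zero part of $H^1(E)$ has type $(0,0)$, that part vanishes. Write $E'=\Delta'(Z)$ and $E''=\Delta''(Z)$. In the Mayer--Vietoris sequence
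$$H^0(E',\Q)\oplus H^0(E'',\Q)\to H^0(E'\cap E'',\Q)\to H^1(E,\Q),$$
the second map has image of weight zero. So the first map is surjective. The resulting functions descend to $Y$ because $Z\to Y$ has connected fibers.
\end{proof}

\begin{corollary}\label{c.boundary}
Let $R\subset\sM_0(e)$ be an irreducible closed subvariety.
\begin{itemize}
\item[(i)] The set $\partial R$ is nonempty if $\dim R\geq 2n-1$, and connected if $\dim R\geq 2n$.
\item[(ii)] If $e\geq n+1$, any two irreducible components of a connected component of $\sM_0(e)$ are joined by a chain of irreducible components in which consecutive ones meet at a point of $\partial\sM_0(e)$.
\end{itemize}
\end{corollary}

\begin{proof}
For (i), we may assume $R\neq\partial R$. Apply Theorem \ref{t.vanishing} to the normalization $Y$ of the inverse image of $R$ in $\sM_2(e)$. Here $m=\dim R+2$, and $\Delta(Y)$ maps onto $\partial R$.

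If (ii) fails, the irreducible components fall into two nonempty groups whose unions meet, but only outside $\partial\sM_0(e)$. By Theorem \ref{t.Gr} and Subsection \ref{ss.stable} (1), this intersection has a component $R$ of dimension at least $e+n-4\geq 2n-3$. Since $\partial R=\emptyset$, Theorem \ref{t.vanishing} (i) gives $\dim\ev(Y)\geq 2n-1$. So the members of $R$ cover $X$, and a general one is free. But a free curve lies on only one irreducible component of $\sM_0(e)$.
\end{proof}

\section{Additive invariants of rational curves}\label{s.invariant}

\begin{definition}
An {\em invariant of level} $e\leq\infty$ is a locally constant function $\varphi$ with values in $\Z$ on the spaces $\sM_0(e')$, $e'\leq e$, whose value on any stable map is the sum of its values on the noncontracted components.
\end{definition}

Let $\varphi$ have level $e-1$. Summing over the noncontracted components defines a function $\partial\varphi$ on $\partial\sM_0(e)$. This space is covered by the closed images of the finitely many connected components of the spaces $\sM_1(s)\times_X\sM_1(e-s)$, and $\partial\varphi$ is constant on each image. So $\partial\varphi$ is locally constant. The invariant extends to level $e$ if and only if $\partial\varphi$ is constant on $\partial M$ for every connected component $M$ of $\sM_0(e)$. If $\partial M$ is empty, the value on $M$ can be chosen freely.

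Every irreducible component of $\sM_0(e)$ has dimension at least $e+n-3$. Hence Corollary \ref{c.boundary} gives the following.

\begin{proposition}\label{p.high}
If $e\geq n+3$, every invariant of level $e-1$ extends to level $e$.
\end{proposition}

\begin{proposition}\label{p.bundle}
For every invariant $\varphi$ of level $\infty$, there is a line bundle $L$ on $X$ with $\varphi(f)=\deg f^*L$ for all $f$.
\end{proposition}

\begin{proof}
Give constant maps the value 0. Choose $x$ as in Theorem \ref{t.Be}, and so general that every free curve deforms to a member of ${\rm Hol}_x$ and every member of ${\rm Hol}_x$ is free. We have $\varphi(\sigma^jf)=\varphi(f)+j\varphi(\gamma)$. By Theorem \ref{t.Be} (ii), the value of $\varphi$ on a free curve depends only on its homology class.

The union of two free curves through $x$ deforms to a free curve. So these classes form a monoid on which $\varphi$ is additive. By Theorem \ref{t.Be} (i), the monoid generates $H_2(X,\Z)$. Thus $\varphi$ defines a homomorphism $H_2(X,\Z)\to\Z$. It is given by a line bundle $L$, since ${\rm Pic}(X)=H^2(X,\Z)$.

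For any $f:\BP^1\to X$, Lemma \ref{l.comb} gives a comb on $f$ which has free teeth and deforms to a free curve. Additivity yields $\varphi(f)=\deg f^*L$.
\end{proof}

\section{Existence of lines}\label{s.lines}

\subsection{The main theorem and its reduction to an extension problem}

\begin{theorem}\label{t.main}
Assume one of the following.
\begin{itemize}
\item[(1)] There is a free rational curve of degree $a<2\iota$ with $3\iota+a\geq n+4$.
\item[(2)] $3\iota>n$.
\end{itemize}
Then $X$ carries a line bundle which has degree $\lfloor e/\iota\rfloor$ on every rational curve of degree $e<3\iota$.
\end{theorem}

In Picard number 1, this line bundle is the ample generator and the curves of degree $\iota$ are lines. So Theorems \ref{t.cover} and \ref{t.third} follow. We deduce Theorem \ref{t.main} from the next proposition, which is proved in Subsections \ref{ss.tail} and \ref{ss.proof}.

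\begin{proposition}\label{p.low}
Suppose that $X$ contains a free rational curve of degree $a<2\iota$. If $e>a$ and $e+a\geq n+4$, then every invariant of level $e-1$ extends to level $e$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t.main}]
A reducible stable map of degree less than $3\iota$ has exactly two components, both of degree less than $2\iota$. So $\varphi=\lfloor\deg/\iota\rfloor$ is an invariant of level $3\iota-1$. By Proposition \ref{p.bundle}, it suffices to extend it to every level $e\geq3\iota$. In case (1), Proposition \ref{p.low} does this.

In case (2), we have $\iota\geq2$. A free curve of degree $a$ with $\iota<a<2\iota$ would put us in case (1). So we may assume that all rational curves of these degrees lie in a proper Zariski closed subset $X'\subset X$. By Proposition \ref{p.high}, we need only consider $3\iota\leq e\leq n+2$. Then $n+1\leq e<4\iota$, and $\partial\varphi$ takes only the values 2 and 3. The value 2 occurs only for two components of degree less than $2\iota$. Both then have degree greater than $\iota$, so they lie in $X'$.

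By Corollary \ref{c.boundary} (ii), it is enough to show that $\partial\varphi$ is constant on $\partial M$ for each irreducible component $M$ of $\sM_0(e)$. This is clear if $M=\partial M$. Otherwise let $Y$ be the normalization of the inverse image of $M$ in $\sM_2(e)$. It has dimension at least $e+n-1\geq2n$. The open and closed subset $D\subset\Delta(Y)$ where $\partial\varphi=2$ satisfies $\ev(D)\subset X'\times X'$. By Theorem \ref{t.vanishing} (ii), it is empty or equal to $\Delta(Y)$.
\end{proof}

\subsection{Curves with a tail}\label{ss.tail}

Fix $a$, $e$ and an invariant $\varphi$ of level $e-1$ as in Proposition \ref{p.low}. In $\sM_2(e+a)$, put
$$\Delta'=\Delta_e,\qquad\Delta''=\bigcup_{s\neq e}\Delta_s.$$
Since $a<2\iota$, a curve of degree $a$ cannot be cut into two parts of positive degree. So a member of $\Delta'\cap\Delta''$ is glued from three parts of degrees $s$, $e-s$ and $a$, all less than $e$. Summing $\varphi$ over the noncontracted components gives a function $\lambda$ on $\Delta'\cap\Delta''$. It is locally constant, for the same reason as $\partial\varphi$.

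\begin{definition}
A {\em test family} is a family of stable maps of degree $e+a$, with irreducible general member, over an irreducible normal quasi-projective variety $S$. Its {\em size} is the dimension of its image in $\sM_0(e+a)$. A point of $S$ is {\em tailed} if its curve has exactly two components, a component $C$ of degree $e$ and a {\em tail} $T$ of degree $a$.
\end{definition}

Let $S$ be a test family of size at least $2n+1$. Choose a normal projective compactification $Y$ of $S_2$ to which the morphism to $\sM_2(e+a)$ extends. By Theorem \ref{t.vanishing} (iii), there are locally constant functions $\lambda'$ on $\Delta'(Y)$ and $\lambda''$ on $\Delta''(Y)$ such that
\begin{equation}\label{e.potential}
\lambda'-\lambda''=\lambda\quad\mbox{ on }\Delta'(Y)\cap\Delta''(Y).
\end{equation}
At a tailed point $s$, choose $x\in C$ and $y\in T$ away from the node, and put
$$\Phi(s)=\lambda'(x,y)-\lambda''(y,x)-\varphi(T).$$
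This does not depend on $x$ and $y$, and it is locally constant on the set of tailed points. It is our candidate for $\varphi(C)$. The next lemma shows in particular that it does not depend on $Y$, $\lambda'$ and $\lambda''$.

\begin{lemma}\label{l.compare}
Let $s^1\in S^1$ and $s^2\in S^2$ be tailed points of test families of size at least $2n+1$. Suppose that an irreducible analytic germ maps to both $(S^1,s^1)$ and $(S^2,s^2)$, and that the two induced families are isomorphic. If their general member is irreducible and their image in $\sM_0(e+a)$ has Zariski closure of dimension at least $2n$, then $\Phi(s^1)=\Phi(s^2)$.
\end{lemma}

\begin{proof}
Take the Zariski closure of the germ in the scheme of isomorphisms between the two families, and normalize it. This gives a test family $S$ of size at least $2n$ mapping to $S^1$ and $S^2$, with a point over $(s^1,s^2)$. Choose a normal projective compactification $Y$ of $S_2$ mapping to the two chosen compactifications. We obtain two solutions of (\ref{e.potential}) on $Y$. Their difference is a locally constant function on $\Delta(Y)$, which is constant by Theorem \ref{t.vanishing} (ii). This constant cancels in $\Phi$.
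\end{proof}

For a family of curves $C\cup T$ as above over an irreducible analytic germ, let $R\subset\sM_0(e)$ be the Zariski closure of the set of curves $C$. Let $R_1\subset\sM_1(e)$ be that of the curves $C$ marked at the node. We call the family {\em large} if
$$\dim R\geq 2n\quad\mbox{ or }\quad\dim R_1=\dim R+1.$$
If $\dim R_1\geq2n$, then the family is large, and $\partial R\neq\emptyset$ by Corollary \ref{c.boundary} (i).

\begin{lemma}\label{l.value}
Let $\Lambda$ be an irreducible analytic germ mapping to the set of tailed points of a test family $S$ of size at least $2n+1$. If the family over $\Lambda$ is large, then $\Phi=\partial\varphi(b)$ on $\Lambda$ for every $b\in\partial R$.
\end{lemma}

\begin{proof}
The stack of stable maps is proper. After an alteration, which preserves $\Phi$ by Lemma \ref{l.compare}, we may assume that $S$ is projective and $Y=S_2$. Replace $\Lambda$ by an irreducible normal projective variety dominating its Zariski closure, over which the family is glued from one-pointed stable maps $(C_w,p_w)$ and tails $T_w$. Then $\Lambda$ maps onto $R_1$. By connectedness, $\lambda'(x,y)$, $\lambda''(y,x)$ and $\varphi(T_w)$ are independent of $w\in\Lambda$ and of $x\in C_w$, $y\in T_w$ away from $p_w$.

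Let $\Lambda_0\subset\Lambda$ be the inverse image of $\partial R$. Let $D$ be the part of $\Delta(\Lambda_2)$ lying over $\Lambda_0$. Define
$$\chi=\lambda'-\partial\varphi(C_w)-\varphi(T_w)\ \mbox{ on }\Delta',\qquad\chi=\lambda''\ \mbox{ on }\Delta''.$$
By (\ref{e.potential}), this is a locally constant function on $D$. For $w\in\Lambda_0$, we have
$$\Phi-\partial\varphi(C_w)=\chi(x,y)-\chi(y,x).$$
Write $\sim$ for the relation of lying in the same connected component of $D$. It suffices to find $w$ over $b$ and points $x,y$ with $(x,y)\sim(y,x)$. Note that a pair stays in $D$ when one point is fixed on one side of a node and the other point moves on the opposite side.

Suppose first that $\dim R_1=\dim R+1$. Then $R_1$ is the whole inverse image of $R$, so we can choose $w$ with $p_w$ lying over a node of $b$. The curve over $w$ consists of a contracted component with three branches: the two sides $C_1,C_2$ of that node, and $T_w$. For $x_i\in C_i$ and $y\in T_w$, we get
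$$(x_2,y)\sim(x_2,x_1)\sim(y,x_1)\sim(y,x_2).$$

Suppose next that $\dim R\geq2n$. Take any $w$ over $b$, and cut $C_w$ at a node into parts $C_1,C_2$ of positive degree with $p_w\in C_1$. For $x_i\in C_i$ and $y\in T_w$, we have $(x_2,y)\sim(x_2,x_1)$ and $(x_1,x_2)\sim(y,x_2)$. Let $Y'\to\Lambda$ be the normal variety parametrizing two further markings on $(C_w,p_w)$. Forgetting $p_w$ gives a morphism $Y'\to\sM_2(e)$, for which $\Delta(Y')$ is connected by Theorem \ref{t.vanishing} (ii). Attaching $T_w$ at $p_w$ maps $\Delta(Y')$ into $D$. Hence $(x_2,x_1)\sim(x_1,x_2)$.
\end{proof}

\subsection{Proof of Proposition \ref{p.low}}\label{ss.proof}

Let $\sV$ be the normalization of an irreducible component of $\sM_1(a)$ containing a free curve. The evaluation $\mu:\sV\to X$ is surjective. Let $\sM_1^{\circ}\subset\sM_1(e)$ be the open set of maps with irreducible domain. We will construct a locally constant function $c$ on $\sM_1^{\circ}\times_X\sV$ and compare it with $\partial\varphi$.

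Fix a point $(C,p,v)$ of this space. Choose a good comb $B$ on $(C,p)$ with teeth of degrees $d_1,\ldots,d_k>e+a$, and put $\tau=\sum(d_j-1)$.

\medskip
{\em Step 1. A neighborhood of the comb with a tail.}
Let $\sB$ be a small neighborhood of $(B,p)$ in its moduli space, and let $\sN$ be the normalization of $\sM_0(e+a+\sum d_j)$. By Lemma \ref{l.comb}, the space $\sD=\sB\times_X\sV$ is normal, and gluing at a general point of any of its components gives a union of two free curves. So the gluing map lifts uniquely to $\sD\to\sN$.

Consider the points of $\sN$ whose curve is $B$ with a curve of degree $a$ attached at $p$. They form a compact algebraic set. Let $K$ be its connected component containing the image of $(B,v)$. The members of $K$ have no nontrivial automorphisms. Hence a small connected neighborhood $U$ of $K$ in $\sN$ carries a universal family. It is normal and irreducible, its general member is irreducible and free, and
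\begin{equation}\label{e.dim}
\dim U=e+a+\textstyle\sum d_j+n-3\ \geq\ 2n+1+\tau+k.
\end{equation}
Let $U_\partial\subset U$ be the locus where the node joining the tail persists.

\medskip
{\em Step 2. Contracting the tail.}
On each component of $B$, choose more than $2\delta$ general points, where $\delta$ is the degree in $\BP^N$ of the members of $U$. Hypersurface germs transverse to $B$ at these points extend them to sections $z_1,\ldots,z_l$ of the universal curve over $U$. Stabilizing the domains with these markings contracts just the tails.

Choose a relative coordinate near $p$ on the stabilized curves, and a general hyperplane in $\BP^N$. Let $\zeta:U\to\C$ be the sum, with multiplicities, of this coordinate over those points of the hyperplane section which lie near $p$ after stabilization. On $U_\partial$, it is a fixed nonzero multiple of the coordinate of the point where the tail is attached. The stabilized domain, the images of the $z_i$, and $\zeta$ define a holomorphic map
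$$U\to\overline{M}_{0,l}\times X^l\times\C.$$
Two maps $\BP^1\to\BP^N$ of degree at most $\delta$ which agree at $2\delta+1$ points are equal. So the image of a point tells whether it lies in $U_\partial$. Outside $U_\partial$, it determines the stable map. On $U_\partial$, it records exactly the curve without its tail and the point of attachment.

In particular, $K$ is a compact fiber, and the map becomes proper after shrinking source and target. Let $\pi:U\to U'$ be its Stein factorization, and put $o=\pi(K)$. Then $U'$ is normal and $\pi$ is an isomorphism outside $U_\partial$. The germ $(U',o)$ does not depend on the auxiliary choices of this step.

Let $G'\subset(U',o)$ be the zero set of the $k$ coordinates on $\overline{M}_{0,l}$ which smooth the nodes of $B$, and put $G=\pi^{-1}(G')$. A member of $G$ consists of $k$ free teeth and a {\em handle} of degree $e+a$. The handle is irreducible outside $U_\partial$ and has a tail on $U_\partial$. For a fixed handle, the teeth and their points of attachment depend on $\tau$ parameters. By (\ref{e.dim}) and Theorem \ref{t.Gr}, the irreducible components $G'_j$ of $G'$ have dimension at least $2n+1+\tau$, and they are linked through intersections of dimension at least $2n+\tau$.

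\medskip
{\em Step 3. A number $c_j$ for each component.}
Suppose that $G'_j\subset\pi(U_\partial)$. Its handles, with the tails removed, have Zariski closure $R^j\subset\sM_0(e)$ of dimension at least $2n$. By Corollary \ref{c.boundary} (i), $\partial\varphi$ takes a single value on $\partial R^j$. Call it $c_j$.

Suppose that $G'_j\not\subset\pi(U_\partial)$. Let $G_j$ be the normalization of its strict transform in $U$. Since $G$ is open in a locally closed algebraic subset of $\sN$, the space $G_j$ with its family of handles is an open subset of a test family of size at least $2n+1$. The map $G_j\to G'_j$ is proper and bimeromorphic, and $G'_j$ is irreducible at $o$. So the fiber over $o$ is connected. It consists of tailed points, and we let $c_j$ be the value of $\Phi$ on it.

In both cases, the following holds.
\begin{itemize}
\item[($*$)] Let an irreducible analytic germ $\Lambda$ map to $G\cap U_\partial$, with its base point going to $K$ and with $\pi(\Lambda)\subset G'_j$. If its family of handles is large, then $c_j=\partial\varphi(b)$ for every $b\in\partial R$.
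\end{itemize}
In the first case, this is because $R\subset R^j$. In the second, some irreducible component of $\Lambda\times_{G'_j}G_j$ maps onto $\Lambda$. Its handles give the same $R$ and $R_1$, so Lemma \ref{l.value} applies.

\medskip
{\em Step 4. The numbers $c_j$ agree.}
Let $I$ be a component of $G'_i\cap G'_j$ of dimension at least $2n+\tau$. If $I\subset\pi(U_\partial)$, choose $\Lambda$ as in ($*$) dominating $I$. Then $\dim R_1\geq2n$, so the family is large and $\partial R\neq\emptyset$. Hence $c_i=c_j$. If $I\not\subset\pi(U_\partial)$, take a component of $G_i\times_{G'}G_j\times_{G'}I$ mapping onto $I$. Its handles have an image of dimension at least $2n$, and Lemma \ref{l.compare} gives $c_i=c_j$. Denote the common value by $c(B,v)$.

This number is locally constant in $(B,v)$, with $(C,p)$ allowed to vary. Indeed, for a nearby pair, the construction gives the germ of $G'$ at a nearby point. This point lies on some $G'_j$. Any branch of $G'_j$ there has the value $c_j$, either because it has the same Zariski closure $R^j$, or because $\Phi$ is locally constant.

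\medskip
{\em Step 5. Independence of the teeth.}
Two sets of teeth can each be compared with a third set, of larger degrees and attached elsewhere, by forming unions. So it suffices to consider a comb $B^+$ obtained by adding teeth to $B$. Mark the objects belonging to $B^+$ by a superscript $+$.

Extend the new points of attachment to sections over $U$ by means of transverse hypersurfaces. Since the new teeth are free, they can be deformed holomorphically with the images of these sections. Attaching them to a general member of $U$ or of $\sD$ gives a union of free curves. So the attaching map lifts uniquely to $U\to\sN^+$, compatibly with the lifts of Step 1. After shrinking $U$, it sends $K$ into $K^+$ and $G$ into $G^+$, and it preserves the handles.

Take any component $G'_j$. If it lies in $\pi(U_\partial)$, choose a germ $\Lambda$ dominating it, and apply ($*$) to $\Lambda$ in $G$ and in $G^+$. Otherwise, a germ of $G_j$ at a point over $o$ lifts to some $G_i^+$ after a finite cover, and Lemma \ref{l.compare} applies. In both cases $c(B,v)=c(B^+,v)$.

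Good combs deform along with $(C,p)$, because their teeth are free. We have thus defined a locally constant function $c$ on $\sM_1^{\circ}\times_X\sV$.

\medskip
{\em Step 6. Conclusion.}
Let $\sV\to\widetilde X\to X$ be the Stein factorization of $\mu$. The function $c$ descends to $\sM_1^{\circ}\times_X\widetilde X$. The finite morphism $\widetilde X\to X$ is open, as $X$ is smooth and $\widetilde X$ is irreducible. Therefore the nonempty set
$$A(C)=\{c(C,p,v)\ :\ (C,p,v)\in\sM_1^{\circ}\times_X\sV\}$$
is a locally constant function of $(C,p)$. In particular, it does not depend on $p$. For $b\in\partial\sM_0(e)$, put $A(b)=\{\partial\varphi(b)\}$.

We claim that $A$ is constant on each irreducible component $M$ of $\sM_0(e)$. This is clear if $M=\partial M$. Otherwise $A$ is constant on the connected set $M\setminus\partial M$. Take $C\in M\setminus\partial M$, any $p$ and $v$, and a good comb on $(C,p)$. Let $\Lambda'$ be an irreducible germ of deformations of $(C,p)$ which is Zariski dense in the inverse image of $M$, and deform the teeth along it. Since $\widetilde X\to X$ is open, some irreducible component of $\Lambda'\times_X\sV$ maps onto $\Lambda'$ and meets the connected component of $\mu^{-1}(\mu(v))$ containing $v$. An irreducible germ $\Lambda$ of this component at such a point satisfies the assumptions of ($*$) for some $j$, with $R=M$ and $\dim R_1=\dim M+1$. Hence $c(C,p,v)=\partial\varphi(b)$ for all $b\in\partial M$. This proves the claim.

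It follows that $A$ is constant on every connected component of $\sM_0(e)$. So $\partial\varphi$ is constant on the boundary of every connected component, and $\varphi$ extends to level $e$. \qed

\end{document}
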